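\documentclass[intlimits]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{theorem}{Theorem}
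\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Optimal ranges for global representations]{Optimal ranges for
global representations of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that in codimension at least three the local-global principle for
representations of positive definite integral quadratic forms holds, for
almost all classes of a genus and almost all congruence and archimedean
conditions, as soon as Siegel's formula predicts many representations of the
given form and of each of its subforms. This range is optimal.
\end{abstract}
\maketitle

Let $f$ be a positive definite integral quadratic form in $n$ variables of
determinant $d$. Ellenberg and Venkatesh \cite{ev} discovered that the
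local-global principle of \cite{hkk}, for representations by $f$ of forms $g$
with large minimum $\mu(g)$, persists in bounded codimension. Schulze-Pillot
\cite{sp} established it for $g$ of rank $m\le n-3$ with local representations
of bounded imprimitivity, under conditions at one auxiliary prime, and observed
that the method does not say how large $\mu(g)$ has to be. Einsiedler,
Lindenstrauss, Mohammadi and Wieser \cite{elmw} removed the auxiliary prime and
proved that $\mu(g)\ge Cd^{a}$ suffices for primitive representations, with an
unspecified exponent $a=a(n)$. Here we determine where the transition takes
place for a typical $f$.

Siegel's formula gives the mean number of representations of $g$ by the forms
in the genus of $f$. Most of these forms cannot represent $g$ if this mean is
small, nor if the corresponding mean for a subform of $g$ is small. We prove
that for $m\le n-3$ there is no other obstruction, up to a factor $d^\eps$. If
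all these means (taken in one genus of representations) are at least $R$, then
the representation numbers of $g$ differ from their mean by a relative error
$O(d^\eps R^{-\delta})$ on average over the genus. In particular, if $\det g$
is prime to $d$ and $g$ is primitively represented locally, almost all classes
represent $g$ once
$$\mu(g)\ge d^{\frac1{n-m-1}+\eps}.$$
The same theorem shows for fixed $f$ that almost every primitive representation
modulo $q$, together with almost every real representation prescribed to within
$\tau$, comes from an integral one once
$$\mu(g)\ge (q/\tau)^{\frac{2n-m-1}{n-m-1}+\eps}.$$
Both exponents are best possible. The theorem also contains the asymptotic
formula of \cite{elmw} for every single class. For $m=1$ the optimal range for
real approximation had been reached by means of modular forms: by Sarnak
\cite{sarnak} for four squares, and by Sardari \cite{sardari} for even $n$, and
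for odd $n$ under the Lindel\"of hypothesis or in a fixed square class. For
$m\ge2$ the question is reduced in \cite{sardari} to unproved bounds for Fourier
coefficients of Siegel modular forms.

We start from the adelic formulation of \cite{ev}, but use no unipotent
dynamics. We first show that the orthogonal complements of the representations
by a typical class are Zariski dense in a Grassmannian, in a quantitative
sense. This is done by intersecting subvarieties with their Hecke translates, a
strategy from work on the Andr\'e--Oort conjecture \cite{ey,daw}, combined with
a drift argument for a height in the spirit of \cite{em}. By a polynomial
construction modelled on Walsh \cite{walsh} (see also \cite{hv}), Zariski
density forces the complements to be well spread modulo many primes. A spectral
gap then gives equidistribution, as it does in Linnik's method \cite{emv}. A
different use of auxiliary polynomials, for $(m,n)=(2,4)$, occurs in \cite{kwy}.

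\vspace{3mm}
Our terminology for lattices is that of \cite{Ki,OM}. Let $F$ be a totally real
number field with ring of integers $\fo$ and absolute norm $N$, and let $(V,Q)$
be a totally positive definite space over $F$ of dimension $n\ge4$, with
$Q(v)=\langle v,v\rangle$. Quadratic lattices $L$ are assumed to satisfy
$\langle L,L\rangle\subseteq\fo$. We write $d(L)$ for the norm of the
discriminant ideal $\disc L$ and $\mu(L)$ for the least value of $NQ(v)$ on
$L\setminus\{0\}$. The letters $C$ and $\delta$ denote positive numbers, large
and small respectively, which depend only on $F$ and $n$ and may change from
line to line. Implied constants may depend in addition on $\eps>0$, which is
arbitrary.

Minkowski's theorems, applied to the trace form, show that $FL$ is spanned by
vectors $v\in L$ with $\Tr Q(v)\ll d(L)$, that $\mu(L)^{\operatorname{rank}L}\ll
d(L)$, and that a genus has $\ll d(L)^C$ classes. The group $O(L)$ has order
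$O(1)$. For a subspace $A$ of $FL$ the ideal $\disc(L\cap A^\perp)$ divides
$\disc L\cdot\disc(L\cap A)$.

We fix a lattice $\Lambda$ on $V$, an integral ideal $\fq\ne0$ and a number
$0<\tau\le1$, and put $d=d(\Lambda)$, $q=N\fq$, $q_\tau=q\tau^{-[F:\Q]}$. All
estimates are uniform in $V,\Lambda,\fq,\tau$. Let $U$ be the group of finite
adeles in $O_V(\A)$ which preserve $\Lambda$ and act trivially on
$\Lambda/\fq\Lambda$.

\begin{definition}
For a subspace $A\subseteq V$ of dimension at most $n-3$ let $G_A=O(A^\perp)$
be its pointwise stabilizer, and put
$$D_A=d(\Lambda\cap A),\qquad \cL_A=G_A(\A)U/U,\qquad X_A=G_A(F)\backslash\cL_A.$$
Let $\nu_A$ be the probability measure on $X_A$ coming from Haar measure. To
$x=gU\in\cL_0$ belongs the lattice $L_x=g\Lambda$. The distance of $gU$ and
$g'U$ is $\infty$ if their finite parts differ, and otherwise the largest of the
operator norms $\|g_v-g'_v\|$ at the real places $v$. We give $X_A$ the quotient
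distance.

A {\em $\tau$-function} is a function $f:X_A\to[-1,1]$ with
$|f(x)-f(x')|\le\dist(x,x')/\tau$. For $E\subseteq X_A$ the least number of
balls of radius $\tau$ covering $E$ is denoted by $\cov_\tau(E)$.
\end{definition}

For $A\subseteq W$ we have $\cL_W\subseteq\cL_A$, and we use the resulting map
$X_W\to X_A$ to apply $\nu_W$ to sets and functions on $X_A$. The space $X_A$ is
a finite disjoint union of pieces $\Gamma\backslash G_A(F\otimes\R)$ with
$|\Gamma|\ll1$. Let $w_A$ be its mass, the sum of the numbers $1/|\Gamma|$, and put
$$h_\tau(A)=w_A\,\tau^{-[F:\Q]\dim G_A},\qquad \rho_\tau(A)=h_\tau(A)/h_\tau(0).$$
Every ball of radius $\tau$ in $X_A$ has measure $\asymp1/h_\tau(A)$, so that
$\cov_\tau(X_A)\asymp h_\tau(A)$.

\vspace{2mm}
{\it Remark.} For $\fq=\fo$ the pieces of $X_0$ are the classes in
$\gen(\Lambda)$. The pieces of $X_A$ are the classes in the genus of
representations (the $O_V(\A)$-orbit) of the inclusion
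$\Lambda\cap A\to\Lambda$, and $\rho_1(A)$ is the mean number of representations
of this genus by a lattice in $\gen(\Lambda)$. In general $\rho_\tau(A)$ is, up
to constants, the mean number of those which satisfy a random congruence
condition modulo $\fq$ and lie within $\tau$ of a random real representation.

\begin{lemma}\label{siegel}
Let $1\le j=\dim A\le n-3$ and $n_j=j(2n-j-1)/2$. Let $\fe\ne0$ be an integral
ideal such that every linear map $\Lambda\cap A\to\fe$ has the form
$\langle\,\cdot\,,v\rangle$ with $v\in\Lambda$. Then the quotient
$$\rho_\tau(A)\Big/\Big(D_A^{(n-j-1)/2}d^{-j/2}q_\tau^{-n_j}\Big)$$
and its reciprocal are both $\ll(N\fe)^C(qdD_A)^\eps$. One may take
$\fe=\disc\Lambda+\disc(\Lambda\cap W)$ for any subspace $W\supseteq A$.
\end{lemma}
\begin{proof}
A linear form on $\Lambda\cap A$ extends to $\Lambda\cap W$ and to $\Lambda$,
and a lattice $L$ contains $\disc L\cdot L^\#$. This gives the last assertion.

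We have $\rho_\tau(A)=\tau^{[F:\Q]n_j}w_A/w_0$. Siegel's theorem for a single
genus of representations, which amounts to the equality of the Tamagawa numbers
of $G_0$ and $G_A$ (see \cite{weil,kneser}), says that
$$w_A/w_0=c(F,n,j)\,D_A^{(n-j-1)/2}d^{-j/2}\prod\nolimits_\fp\alpha_\fp .$$
Here $\alpha_\fp$ is the local density of the $U_\fp$-orbit of a basis
$a=(a_1,\dots,a_j)$ of $(\Lambda\cap A)_\fp$, that is, its volume in the fibre
of the Gram map $\Lambda_\fp^j\to{\rm Sym}_j(\fo_\fp)$.

Put $b=\ord_\fp(2\fe)$, $c=\ord_\fp\fq$ and $u=\max(c,1)+2b$. We claim that the
orbit contains every $a'\equiv a\bmod\fp^u$ with the same Gram matrix. Indeed,
let $x_i=(a_i+a_i')/2$ and $z_i=a_i'-a_i$. The matrix $\langle x_i,z_l\rangle$
is skew, and since $u>b$ there are $y_l\in\fe^{-1}\Lambda_\fp$ with
$\langle x_i,y_l\rangle=\delta_{il}$. The map
$$Sv=\sum_i\big(\langle v,y_i\rangle z_i-\langle v,z_i\rangle y_i\big)
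+\sum_{i,l}\langle x_i,z_l\rangle\langle v,y_i\rangle y_l$$
is skew, sends $x_i$ to $z_i$ and satisfies
$\frac12S\Lambda_\fp\subseteq\fp^{\max(c,1)}\Lambda_\fp$. So
$(1-\frac12S)^{-1}(1+\frac12S)$ lies in $U_\fp$ and sends $a$ to $a'$.

The image of the differential of the Gram map at $a$ contains
$\fp^b\,{\rm Sym}_j(\fo_\fp)$. By Hensel's lemma the set of the $a'$ above has
therefore volume $(N\fp)^{-un_j+O(b)}$. The orbit is a union of at most
$(N\fp)^{(u-c)nj}$ such sets. Hence $\alpha_\fp=(N\fp)^{-cn_j+O(b)}$ if
$\fp\mid2\fe\fq$.

For the other primes the Gram map is smooth at $a$. By Witt's theorem over local
rings \cite[\S4]{kneser} the orbit consists of all tuples with the given Gram
matrix which are independent modulo the radical of $\Lambda/\fp\Lambda$. The
usual count over the residue field gives $\alpha_\fp\asymp1$. Because of
$n-j\ge3$ it gives $\alpha_\fp=1+O((N\fp)^{-2})$ if moreover $\fp$ does not
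divide $\disc\Lambda\cdot\disc(\Lambda\cap A)$. Multiplying these estimates
proves the lemma.
\end{proof}

Taking $\fe=\disc\Lambda$ and using $w_0\ll(qd)^C$ we obtain
\begin{equation}\label{crude}
D_A\ll(qd/\tau)^C\rho_\tau(A)^2,\qquad 1\ll h_\tau(A)\ll(qdD_A/\tau)^C .
\end{equation}

\begin{lemma}\label{finite}
Let $\bar V$ be a regular quadratic space of dimension between $3$ and $n$ over
a field with $p$ elements, $p$ odd.
\begin{enumerate}
\item A nonzero bilinear form on $\bar V$ vanishes on a proportion $O(1/p)$ of
the pairs of isotropic lines.
\item Let $\varphi$ be a function on the isotropic lines with $|\varphi|\le1$,
and let $\varphi(\bar K)$ denote its mean over the isotropic lines in a subspace
$\bar K$. If $\bar K$ runs through an $O(\bar V)$-orbit of regular subspaces of
dimension at least $3$, the mean of $|\varphi(\bar K)-\varphi(\bar V)|^2$ is
$O(1/p)$.
\end{enumerate}
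\end{lemma}
\begin{proof}
There are $\asymp p^{\dim\bar V-2}$ isotropic lines. A hyperplane is not totally
isotropic and so contains a proportion $O(1/p)$ of them. This gives (1).

For (2) we may assume $\varphi(\bar V)=0$. Choose $\bar K$ at random and then two
independent isotropic lines in $\bar K$. By (1) they are orthogonal with
probability $O(1/p)$, and the same holds for two independent isotropic lines in
$\bar V$. By Witt's theorem the non-orthogonal pairs form one orbit of
$O(\bar V)$. So the two distributions on pairs differ by $O(1/p)$ in total
variation, and the assertion follows on integrating $\varphi(e)\varphi(e')$.
\end{proof}

We call a prime $\fp$ {\em good for $A$} if it does not divide
$2\fq\disc\Lambda\cdot\disc(\Lambda\cap A)$. For such $\fp$ and $x\in\cL_A$ the
lattice $(L_x\cap A^\perp)_\fp$ is unimodular and splits off in $(L_x)_\fp$. An
isotropic line $e$ in its reduction determines a Kneser neighbour
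$x(e)\in\cL_A$. To obtain it, lift a generator of $e$ to the first vector of a
hyperbolic pair in $(L_x\cap A^\perp)_\fp$, multiply the two vectors by
$\pi^{-1}$ and $\pi$, where $\pi$ is a prime element, and keep their complement
and all other places unchanged. We call $x(e)$ an {\em $A$-neighbour} of $x$. It
depends only on $x$ and $e$, so that for $A\subseteq W$ and $\fp$ good for both
every $W$-neighbour is an $A$-neighbour. There are $\ll(N\fp)^{n-2}$ neighbours,
and each $e$ maps the ball of radius $\tau$ about $x$ isometrically onto that
about $x(e)$.

Let $T_{A,\fp}f(x)$ be the mean of $f$ over the $A$-neighbours of $x$. The
neighbour relation is symmetric, and the random walk it defines is stationary
and reversible for $\nu_A$. Thus the Hecke operator $T_{A,\fp}$ is self-adjoint
and preserves $\nu_A$. It maps $\tau$-functions to $\tau$-functions. By a {\em
spinor genus} in $X_A$ we mean the image of an orbit of the adelic spin group of
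$A^\perp$. The operator $T_{A,\fp}$ permutes the indicator functions of the
spinor genera.

\begin{lemma}\label{gap}
The space $X_A$ consists of $\ll(qdD_A)^\eps$ spinor genera. For every
$W\supseteq A$ with $\dim W\le n-3$ they all have the same $\nu_W$-measure.
There is $\theta\in(0,\frac14]$, depending only on $F$ and $n$, such that
$\|T_{A,\fp}f\|_2\ll(N\fp)^{-\theta}\|f\|_2$ whenever $\fp$ is good for $A$ and
$f$ has mean zero on each spinor genus. Consequently all $f\in L^2(X_A)$ satisfy
\begin{equation}\label{mix}
\|T_{A,\fp}f\|_2^2\ll(N\fp)^{-2\theta}\|f\|_2^2+(qdD_A)^\eps\|f\|_1^2 .
\end{equation}
\end{lemma}
\begin{proof}
The spinor genera are the fibres of a map to a finite abelian quotient of
$G_A(\A)$, given by determinant and spinor norm. All totally positive numbers
are spinor norms of global rotations, and at a good prime $U\cap G_A(\A)$
contains reflections of every unit spinor norm. So each bad prime contributes a
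bounded factor to the order of the quotient. As $\dim W^\perp\ge3$, the group
$G_W(\A)$ maps onto it (see \cite[91:6, 101:8]{OM} for these facts). This proves
the first two assertions.

Consider two successive neighbour steps. By Lemma \ref{finite}, with probability
$1-O(1/N\fp)$ the second line is not orthogonal to the line leading back. The
two steps then amount to right translation by an element of the double coset of
the rotation $a$ which multiplies a hyperbolic pair by $\pi^{-2},\pi^2$. This
rotation comes from the spin group. Regarding $f$ as a function on
$G_A(F)\backslash G_A(\A)$, we get
$$\|T_{A,\fp}f\|_2^2\le|\langle af,f\rangle|+O(1/N\fp)\|f\|_2^2,$$
and $f$ has mean zero on every orbit of the adelic spin group. We now use the
uniform spectral gap for simply connected almost simple groups
\cite[\S4]{emmv}: matrix coefficients of spherical unit vectors of mean zero on
the adelic quotient are bounded by a fixed positive power of the Harish-Chandra
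function. For our groups it follows from \cite{oh} if $\dim A^\perp\ge5$, and
from \cite{gj} and the Jacquet--Langlands correspondence in dimensions $3$ and
$4$. (In dimension $4$ the element $a$ is unbounded in each simple factor.) It
gives $|\langle af,f\rangle|\ll(N\fp)^{-2\theta}\|f\|_2^2$. Subtracting from a
general $f$ its means on the spinor genera yields (\ref{mix}).
\end{proof}

From now on $W$ is a subspace of dimension at most $n-3$, and we put
$K=W^\perp$, $k=\dim K\ge3$ and $\fh=\so(K)$. The next lemma shows that a tensor
which is not invariant under $\fh$ grows along the walk on $\cL_W$. Let $\fp$ be
good for $W$. For a tensor $t\in V^{\otimes i}$ define
$t^*\in\Hom(\fh,V^{\otimes i})$ by $t^*(Y)=Yt$. For $y\in\cL_W$ put
$\fh_y=\bigwedge^2(L_y\cap K)_\fp\subset\fh_\fp$ and
$\cM_y=\Hom(\fh_y,(L_y)_\fp^{\otimes i})$, and let $\|\cdot\|_y$ be the
$\fp$-adic norm with unit ball $\cM_y$.

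\begin{lemma}\label{drift}
If $t^*\ne0$, then $\|t^*\|_{y'}>\|t^*\|_y$ for all but a proportion
$O((N\fp)^{-1/2})$ of the $W$-neighbours $y'$ of $y$. The implied constant does
not depend on $i$.
\end{lemma}
\begin{proof}
Scale $t$ so that $\|t^*\|_y=1$, and let $c\ne0$ be the reduction of $t^*$ in
$\cM_y/\fp\cM_y$. The reduction $\bar\fh$ of $\fh_y$ is the Lie algebra
$\so(\bar K)=\bigwedge^2\bar K$, where $\bar K$ is the reduction of $L_y\cap K$,
and it is perfect since $k\ge3$. We have $c([Y,Y'])=Yc(Y')-Y'c(Y)$. If $\bar\fh$
annihilated $c$ we would also have $Yc(Y')=c([Y,Y'])$ for all $Y,Y'$. This gives
$c([Y,Y'])=2c([Y,Y'])$ and so $c=0$. Hence there is a nonzero alternating form
$\omega$ on $\bar K$ which vanishes on the annihilator of $c$ in $\bar\fh$.

Call $e$ exceptional if $\|t^*\|_{y(e)}\le1$. Let $e,e'$ be exceptional and not
orthogonal, and lift them to a hyperbolic pair. The pair defines a one parameter
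torus $a(\cdot)$ for which $\cM_y$ is the direct sum of its weight spaces, and
$\cM_{y(e)}=a(\pi)\cM_y$, $\cM_{y(e')}=a(\pi)^{-1}\cM_y$. Since $t^*$ lies in all
three lattices, its components of nonzero weight are divisible by $\pi$. So
$e\wedge e'$ annihilates $c$, and $\omega(e,e')=0$. By Lemma \ref{finite} the
pairs of exceptional lines form a proportion $O(1/N\fp)$ of all pairs.
\end{proof}

Let $A\subsetneq W$. We write $\Gr$ for the Grassmannian $\Gr_k(A^\perp)$ in its
Pl\"ucker embedding and $s$ for its dimension. A {\em subvariety} will mean an
$F$-irreducible closed subvariety $Z\ne\Gr$. Let $\fl_Z$ be the Lie algebra of
the stabilizer of $Z$ in $G_A$. The {\em blocks} of $Z$ are the maximal
subspaces $K'\subseteq A^\perp$ with $\dim K'\ge3$ and $\so(K')\subseteq\fl_Z$.
The following lemma takes the place of the description of intermediate groups
in \cite{ev}.

\begin{lemma}\label{blocks}
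A subvariety $Z$ has at most $n$ blocks. One can attach to it a tensor $t_Z$,
determined up to a scalar and compatibly with the action of $G_A(F)$, with the
following property. If $K\in Z$ and $t_Z^*=0$, then $K$ is contained in a block
$K'$ of $Z$, and $\Gr_k(K')\subseteq Z$. In particular $K'\ne A^\perp$.
\end{lemma}
\begin{proof}
Let $K'$ be a block with complement $K_1$ in $A^\perp$, so that
$\so(A^\perp)=\so(K')\oplus(K'\wedge K_1)\oplus\so(K_1)$. As $K'$ is absolutely
irreducible under $\so(K')$, we have $\fl_Z\cap(K'\wedge K_1)=K'\wedge K_2$ for
a subspace $K_2\subseteq K_1$. A nonzero $v\in K_2$ would give
$\so(K'+Fv)\subseteq\fl_Z$, so $K_2=0$. Taking brackets with $\so(K')$ we see
that the elements of $\fl_Z$ have no component in $K'\wedge K_1$. Thus every
block is an irreducible $\fl_Z$-submodule. Distinct blocks therefore intersect
in $0$, so each is annihilated by the Lie algebra of the other, and they are
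orthogonal.

Take the least degree in which the forms in the Pl\"ucker coordinates vanishing
on $Z$ define $Z$ as a set, and let $t_Z$ span the top exterior power of this
space of forms. Identifying $A^\perp$ with its dual we regard $t_Z$ as a tensor.
Its line has the same stabilizer as $Z$. So $t_Z^*=0$ implies
$\so(K)\subseteq\fl_Z$, and $K$ lies in a block $K'$. The orbit of $K$ under the
algebraic group $SO(K')$ lies in $Z$ and is dense in $\Gr_k(K')$.
\end{proof}

We put
$$\Delta=2qdD_AD_W/\tau,\qquad h^*_\tau(A)=\inf_{A\subsetneq A'\subseteq W}h_\tau(A').$$
Call a vector $v$ {\em short} if $\Tr Q(v)\le C_0dD_W$, where the constant $C_0$
is such that $K$ is spanned by short vectors of $L_y$ for every $y\in\cL_W$. For
a number $P$ let $\cP$ be the set of primes which are good for $A$ and $W$ and
satisfy $P\le N\fp\le2P$. We always assume $P\ge P_0=C\log\Delta$, so that
$|\cP|\asymp P/\log P$.

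\begin{lemma}\label{sieve}
Let $x\in\cL_A$ and $L=L_x\cap A^\perp$. For each $\fp\in\cP$ let a set of at
most $P^{s-1/4}$ subspaces of dimension $k$ of $L/\fp L$ be given, to be called
heavy. Then there is a hypersurface of degree $\ll P$ in $\Gr$, defined over
$F$, with the following property. If $K_1\in\Gr$ is spanned by short vectors of
$L$ and does not lie on the hypersurface, then the reduction of $L\cap K_1$ is
heavy for a proportion $\ll P^{-1/(8s)}\log\Delta$ of the $\fp\in\cP$.
\end{lemma}
\begin{proof}
Choose a basis of $A^\perp$ consisting of vectors $v\in L$ with
$\Tr Q(v)\ll\Delta$. The scalar products with its exterior products are
Pl\"ucker coordinates which are integral on $\bigwedge^kL$. Select $s+1$ of them
which are algebraically independent on the cone over $\Gr$, and consider the
forms $\Phi$ in these of degree $l=\lceil P^{1-1/(8s)}\rceil$ with coefficients
in $\Z$. They make up a free group of rank $\gg P^{s-1/8}$.

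The vanishing of $\Phi$ modulo $\fp$ at one heavy subspace defines a subgroup of
index at most $2P$. All these conditions together define a subgroup of index
$\exp(O(P^{s+3/4}))$. By the box principle it contains some $\Phi\ne0$ with
coefficients of size $\exp(O(P^{7/8}))$, and this $\Phi$ cuts out a hypersurface
in $\Gr$.

Let $z$ be the exterior product of $k$ short vectors of $L$ spanning $K_1$. Then
$\Phi(z)$ is a nonzero element of $\fo$ with $\log|N\Phi(z)|\ll l\log\Delta$. If
the reduction of $L\cap K_1$ is heavy at $\fp$, then $z$ reduces to a multiple
of its Pl\"ucker vector, so $\fp$ divides $\Phi(z)$. This can happen for
$\ll l\log\Delta/\log P$ primes in $\cP$.
\end{proof}

A {\em family} $\cZ$ assigns to each $x\in\cL_A$ a finite set $\cZ(x)$ of
subvarieties, measurably and with $\cZ(\gamma x)=\gamma\cZ(x)$ for
$\gamma\in G_A(F)$. It is supported on $E\subseteq X_A$ if $\cZ(x)$ is empty for
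$x$ not above $E$. It has {\em degree at most $B$ at scale $\tau$} if, for each
ball of radius $\tau$ in $\cL_A$, the degrees of all subvarieties occurring at
the points of the ball add up to at most $B$. We write $\nu_W(\cZ)$ for the
measure of the set of $y\in X_W$ such that $K$ lies on a member of $\cZ(y)$.

The next three propositions are parts of an induction on $i$ proving the
following statement.
\begin{quote}
${\bf (N_i)}$: {\it For all $\Lambda,\fq,\tau$, all $A\subseteq W$ with
$\dim W-\dim A\le i$ and all Borel sets $E\subseteq X_A$ one has}
$$\nu_W(E)\ll\Delta^\eps\Big(\cov_\tau(E)\Big/\inf_{A\subseteq A'\subseteq W}h_\tau(A')\Big)^\delta.$$
\end{quote}
The statement ${\bf (N_0)}$ follows from the estimate for the measure of a ball.

\begin{proposition}\label{dense}
Let $\dim W-\dim A=i\ge1$ and assume ${\bf (N_{i-1})}$. Let $\cZ$ be a family of
degree at most $B\ge1$ at scale $\tau$ which is supported on $E$, and put
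$\xi=\cov_\tau(E)/h^*_\tau(A)$. Then
$$\nu_W(\cZ)\ll\Delta^\eps B^C\xi^\delta .$$
\end{proposition}
\begin{proof}
We may assume $0<\xi\le1$. We use induction on the largest dimension $r<s$ of a
member of the family, starting with the empty family. Let $P\ge P_0$ and fix
$\fp\in\cP$. Choose $y$ according to $\nu_W$ and two independent random
$W$-neighbours $y_1,y_2$ of $y$. By the Cauchy--Schwarz inequality there are,
with probability at least $\nu_W(\cZ)^2$, members $Z_1\in\cZ(y_1)$ and
$Z_2\in\cZ(y_2)$ which both contain $K$. By Lemma \ref{blocks} one of the
following then holds.
\begin{enumerate}
\item[a)] $Z_1\ne Z_2$.
\item[b)] $Z_1=Z_2=Z$ and $t_Z^*\ne0$.
\item[c)] $Z_1=Z_2=Z$ has a block $K'\supseteq K$ with
$\Gr_k(K')\subseteq Z$, and $K'$ is not spanned by short vectors of $L_{y_1}$.
\item[d)] $Z_1=Z_2=Z$ has a block $K'\supseteq K$ with $K'\ne A^\perp$ which is
spanned by short vectors of $L_{y_1}$.
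\end{enumerate}

For a) and c) we define a new family $\cZ'$. Into $\cZ'(x)$ we put the
components of all $Z_1\cap Z_2$ with $Z_1\ne Z_2$, where $Z_1\in\cZ(x)$,
$Z_2\in\cZ(x')$ and $x'$ is an $A$-neighbour of an $A$-neighbour of $x$. We add
the varieties $\Gr_k(K'')$, where $K'$ is a block of some $Z\in\cZ(x)$ with
$\Gr_k(K')\subseteq Z$, and $K''$ is the span of the short vectors in
$L_x\cap K'$, provided $k\le\dim K''<\dim K'$. This family is supported on $E$
and its members have dimension less than $r$. By B\'ezout's inequality
\cite[Example 12.3.1]{fulton} it has degree $\ll P^{2n}B^2$ at scale $\tau$. In
cases a) and c) the point $K$ lies on a member of $\cZ'(y_1)$. By induction
these cases have probability $\ll\Delta^\eps(PB)^C\xi^\delta$.

Case b) is symmetric in $y_1,y_2$. Its probability is therefore at most twice
the probability that some $Z\in\cZ(y_1)$ satisfies $t_Z^*\ne0$ and
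$\|t_Z^*\|_{y_2}\le\|t_Z^*\|_{y_1}$. Given $y_1$, there are at most $B$ choices
of $Z$, and by reversibility $y$ and $y_2$ arise from $y_1$ by two random steps.
Applying Lemma \ref{drift} to both steps we see that b) has probability
$\ll BP^{-1/2}$.

In case d) put $A'=K'^\perp$, so that $A\subsetneq A'\subseteq W$. As $G_W$
preserves $K'$, we have $d(\Lambda\cap K')=d(L_{y_1}\cap K')\le\Delta^C$, and
hence $D_{A'}\le\Delta^C$. For each $A'$ with these properties let
$E_{A'}\subseteq X_{A'}$ be the set of $z$ such that $A'^\perp$ is a block of a
member of $\cZ(z)$. We claim that
\begin{equation}\label{cover}
\cov_\tau(E_{A'})\ll B\cov_\tau(E).
\end{equation}
Cover $E$ by $\cov_\tau(E)$ balls and lift them to $\cL_A$. If $z\in\cL_{A'}$
lies above $E_{A'}$, some $\gamma\in G_A(F)$ moves $z$ into one of the balls,
say with centre $x$, and $\gamma A'^\perp$ is one of at most $nB$ blocks
occurring on that ball. Once ball and block are given, $\gamma$ restricts to an
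isometry of $\Lambda\cap A'=L_z\cap A'$ onto the given lattice
$L_x\cap\gamma A'$. There are $O(1)$ such isometries. If $(z,\gamma)$ and
$(z',\gamma')$ give the same one, then $\gamma^{-1}\gamma'\in G_{A'}(F)$, so $z$
and $z'$ have distance at most $2\tau$ in $X_{A'}$. This proves (\ref{cover}).

From ${\bf (N_{i-1})}$ we now get $\nu_W(E_{A'})\ll\Delta^\eps(B\xi)^\delta$.
Each point of $X_W$ lies above at most $nB$ of the sets $E_{A'}$, so
$\sum_{A'}\nu_W(E_{A'})\le nB$. In case d) both $y_1$ and $y_2$ lie above the
same $E_{A'}$. By (\ref{mix}), applied on $X_W$, this has probability at most
$$\sum_{A'}\|T_{W,\fp}1_{E_{A'}}\|_2^2
\ll\sum_{A'}\big(P^{-2\theta}\nu_W(E_{A'})+\Delta^\eps\nu_W(E_{A'})^2\big)
\ll BP^{-2\theta}+\Delta^{2\eps}B^2\xi^\delta .$$

Altogether $\nu_W(\cZ)^2\ll BP^{-2\theta}+\Delta^{2\eps}(PB)^C\xi^\delta$. The
choice $P=\max(P_0,\xi^{-\delta/(2C)})$ completes the induction step.
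\end{proof}

\begin{proposition}\label{invariant}
Let $\dim W-\dim A=i\ge1$ and assume ${\bf (N_{i-1})}$. Let $f$ be a
$\tau$-function on $X_A$ vanishing outside $E$, and put
$\xi=\cov_\tau(E)/h_\tau^*(A)$. Then for every $P\ge P_0$ there is $\fp\in\cP$
with
$$|\nu_W(f)-\nu_W(T_{A,\fp}f)|\ll\Delta^\eps(P^{-\delta}+P^C\xi^\delta).$$
\end{proposition}
\begin{proof}
Since $\nu_W(f)=\nu_W(T_{W,\fp}f)$, it suffices to bound the mean over
$\fp\in\cP$ of
\begin{equation}\label{difference}
\int_{X_W}|T_{W,\fp}f(y)-T_{A,\fp}f(y)|\,d\nu_W(y).
\end{equation}
The integrand vanishes unless $y$ lies above the set $E'$ of all $A$-neighbours
of points of $E$ at primes in $\cP$. Put $\tau'=\tau/P$ and take a maximal
$\tau'$-separated set of points $x_a$ in $E'$. There are $\ll P^C\cov_\tau(E)$ of
them. We divide $E'$ into Borel cells, the $a$-th one lying within $\tau'$ of
$x_a$, and lift the $x_a$ to $\cL_A$. For $y$ above the $a$-th cell we choose,
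measurably, $\gamma\in G_A(F)$ with $\dist(\gamma y,x_a)\le\tau'$, and put
$K(y)=\gamma K$. This subspace is spanned by short vectors of $L_{x_a}$.

Fix $a$ and $\fp$. Let $\bar V$ and $\bar K(y)$ be the reductions modulo $\fp$
of $L_{x_a}\cap A^\perp$ and $L_{x_a}\cap K(y)$. The $\bar K(y)$ are regular and
isometric to one another, so they lie in one orbit of $O(\bar V)$, which has
$\ll P^s$ elements. With $\varphi(e)=f(x_a(e))$ the integrand in
(\ref{difference}) equals
$$|\varphi(\bar K(y))-\varphi(\bar V)|+O(1/P),$$
because $f$ is a $\tau$-function. Let $\sigma$ be the distribution of
$\bar K(y)$ under $\nu_W$ conditioned on the cell (we ignore cells of measure
zero), and call $\bar K$ heavy if $\sigma(\bar K)>P^{-s+1/4}$. By the
Cauchy--Schwarz inequality and Lemma \ref{finite},
$$\sum_{\bar K\text{ not heavy}}\sigma(\bar K)\,|\varphi(\bar K)-\varphi(\bar V)|
\ll\big(P^{-s+1/4}\cdot P^s\cdot P^{-1}\big)^{1/2}=P^{-3/8}.$$

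There are at most $P^{s-1/4}$ heavy subspaces for each $\fp$, so Lemma
\ref{sieve} provides a hypersurface $H_a$ for each cell. The mean over $\fp$ of
the probability that $\bar K(y)$ is heavy is $\ll P^{-1/(8s)}\log\Delta$ plus
the probability that $K(y)$ lies on the hypersurface of its cell.

To bound the latter let $\cZ(x)$ consist of the components of all
$\gamma^{-1}H_a$ with $\gamma\in G_A(F)$ and $\dist(\gamma x,x_a)\le\tau'$. Only
$O(1)$ pairs $(\gamma,a)$ occur on a ball of radius $\tau'$, because the $x_a$
are separated and automorphism groups have bounded order. So $\cZ$ has degree
$\ll P$ at scale $\tau'$, and it is supported on $\ll P^C\cov_\tau(E)$ balls of
radius $\tau'$. As $h^*_{\tau'}(A)\ge h^*_\tau(A)$, Proposition \ref{dense} at
scale $\tau'$ gives $\nu_W(\cZ)\ll\Delta^\eps P^C\xi^\delta$.
\end{proof}

\begin{proposition}\label{relative}
The statement ${\bf (N_i)}$ holds for all $i$. For $A\subsetneq W$ and every
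$\tau$-function $f$ on $X_A$ one has
$$|\nu_W(f)-\nu_A(f)|\ll\Delta^\eps\big(h_\tau(A)/h_\tau^*(A)\big)^\delta .$$
\end{proposition}
\begin{proof}
Assume ${\bf (N_{i-1})}$ and let $\dim W-\dim A=i$. Denote by $\xi$ the quotient
appearing in ${\bf (N_i)}$ for a nonempty set $E$. Put $P=\xi^{-\delta_1}$,
where $\delta_1\le\frac13$ is so small that the second term in Proposition
\ref{invariant} does not exceed the first. We may assume that $P/\Delta^\eps$ is
larger than any given constant, since otherwise there is nothing to prove. With
$\kappa=P^{-\delta_2}$ for a small $\delta_2$ we define $\tau$-functions
$$f_0=\max(0,1-\dist(\cdot,E)/\tau),\qquad f_{l+1}=\max(0,T_lf_l-\kappa),$$
where $T_l$ is the operator provided by Proposition \ref{invariant} for $f_l$.

Let $\beta_l=\cov_\tau(\{f_l\ne0\})/h_\tau(A)$. Then $\beta_0\ll\xi$ and
$\|f_l\|_2^2\le\|f_l\|_1\ll\beta_l$. On the ball of radius $\kappa\tau/2$ about
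a point with $f_{l+1}\ne0$ we have $T_lf_l\ge\kappa/2$. Taking a maximal
$\kappa\tau$-separated set of such points and using (\ref{mix}) we find
$$\beta_{l+1}\ll\kappa^{-C}\|T_lf_l\|_2^2
\ll\kappa^{-C}(P^{-2\theta}+\Delta^\eps\beta_l)\beta_l .$$
We choose $\delta_2$ so that $\kappa^{-C}\le P^\theta$. As
$\Delta^\eps\beta_0\ll P^{-2}$, it follows inductively that
$\beta_{l+1}\le\beta_l/2$. By (\ref{crude}) we have $f_l=0$ for some
$l\ll\log\Delta$. On the other hand Proposition \ref{invariant} gives
$$\nu_W(f_l)\le\nu_W(f_{l+1})+\kappa+O(\Delta^\eps P^{-\delta}).$$
Summing over $l$ we obtain $\nu_W(E)\le\nu_W(f_0)\ll\Delta^{2\eps}\xi^\delta$,
with a new $\delta$. This is ${\bf (N_i)}$.

For the second assertion put $\xi=h_\tau(A)/h_\tau^*(A)$ and choose $P$ as
before; again we may assume that $P/\Delta^\eps$ is large. We apply Proposition
\ref{invariant} with $E=X_A$ to $f_0=f$ and successively to $f_{l+1}=T_lf_l$.
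Each step preserves $\nu_A(f_l)$ and changes $\nu_W(f_l)$ by
$\ll\Delta^\eps P^{-\delta}$. Write $f_l=f_l'+f_l''$, with $f_l'$ constant and
$f_l''$ of mean zero on each spinor genus. By Lemma \ref{gap} we have
$\nu_W(f_l')=\nu_A(f)$ and $\|f_l''\|_2\le2^{-l}$. On balls of radius at most
$1$ the function $f'_l$ is constant and $f_l''$ has Lipschitz constant $1/\tau$.
Hence $\|f_l''\|_\infty^C\ll h_\tau(A)\|f_l''\|_2^2$. By (\ref{crude}) we have
$h_\tau(A)\ll\Delta^C$ and $\xi\gg\Delta^{-C}$. So $\|f_l''\|_\infty\le\xi$ for
some $l\ll\log\Delta$, and the assertion follows.
\end{proof}

It remains to remove the discriminant $D_W$ from the error term.

\begin{theorem}\label{main}
Let $\Lambda,\fq,\tau$ be as before, let $M=\Lambda\cap W$ be a primitive
sublattice of rank $m$ with $1\le m\le n-3$, and put
$$R=\inf_{0\ne A\subseteq W}\rho_\tau(A).$$
Then every $\tau$-function $f$ on $X_0$ satisfies
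\begin{equation}\label{sharp}
|\nu_W(f)-\nu_0(f)|\ll(qd/\tau)^\eps R^{-\delta}.
\end{equation}
Conversely, the points of $X_0$ within distance $\tau$ of the image of $X_W$
form a set of measure $\ll R$.

In terms of the minimum one has, with $\fe=\disc\Lambda+\disc M$,
\begin{equation}\label{minimum}
|\nu_W(f)-\nu_0(f)|\ll(N\fe)^C(q_\tau d)^\eps\,\Theta^{-\delta},
\qquad\Theta=\frac{\mu(M)^{n-m-1}}{d\,q_\tau^{2n-m-1}} .
\end{equation}
Here $C$ and $\delta>0$ depend only on $F$ and $n$, and the implied constants
only on $F$, $n$ and $\eps$.
\end{theorem}
\begin{proof}
For each $A\subseteq W$ the image of $X_W$ lies in that of $X_A$, which is
covered by $\ll h_\tau(A)$ balls of radius $\tau$. This gives the converse.

We prove (\ref{sharp}) by induction on $m$ and may assume $R\ge1$. Put
$Y=2qd/\tau$ and $B=RD_W^{1/(4n)}$. Choose $A\subseteq W$, possibly $0$ or $W$,
for which $\rho_\tau(A)B^{-\dim A}$ is least. Such an $A$ exists by
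(\ref{crude}), as only finitely many subspaces have bounded $D_A$. Comparison
with the zero space gives $\rho_\tau(A)\le B^n$, so that by (\ref{crude})
$$D_A\ll Y^CR^{2n}D_W^{1/2}.$$
If $A=W$, this shows $D_W\ll(YR)^C$, and Proposition \ref{relative} for the pair
$0\subsetneq W$ gives the bound $(YR)^{C\eps}R^{-\delta}$, which suffices. If
$A\ne W$, the choice of $A$ implies $h^*_\tau(A)\ge Bh_\tau(A)$. Proposition
\ref{relative}, applied to the pull back of $f$ to $X_A$, gives for small $\eps$
$$|\nu_W(f)-\nu_A(f)|\ll(YRD_W)^{C\eps}B^{-\delta}\ll Y^{C\eps}R^{-\delta/2}.$$
Either $A=0$, or the induction hypothesis applies to $\nu_A(f)-\nu_0(f)$.

For (\ref{minimum}) we may assume $\Theta\ge1$. Then $\mu=\mu(M)$ satisfies
$q_\tau\le\mu\le\Theta dq_\tau^{2n}$. If $A\subseteq W$ has dimension $j\ge1$,
we have $D_A\gg\mu^j$, and Lemma \ref{siegel} gives
$$\rho_\tau(A)\gg(N\fe)^{-C}(qd\mu^j)^{-\eps}
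\big(\Theta\,(\mu/q_\tau)^{m-j}\big)^{j/2}
\gg(N\fe)^{-C}(q_\tau d)^{-C\eps}\Theta^{1/3}.$$
So (\ref{minimum}) follows from (\ref{sharp}).
\end{proof}

We now translate the Theorem into statements on representation numbers. Let
${\bf E}$ denote the mean over the classes $L$ in $\gen(\Lambda)$ with the
weights $1/|O(L)|$. We write $r^*(L,M)$ for the number of primitive
representations of $M$ by $L$ and $r^*(\gen(\Lambda),M)$ for its mean. If $\cO$
is a genus of representations of $M$, we write $r_\cO(L)$ for the number of
representations by $L$ which belong to it. For $M'\subseteq M$ we let $\cO|M'$
be the genus of their restrictions to $M'$.

\begin{corollary}\label{classes}
Let $M$ be a lattice of rank $m\le n-3$ which is primitively represented by
$\Lambda$ locally everywhere.
\begin{enumerate}
\item Let $\cO$ be a genus of primitive representations of $M$ by
$\gen(\Lambda)$, and let $R$ be the infimum of ${\bf E}\,r_{\cO|M'}$ over the
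primitive sublattices $M'\ne0$ of $M$. Then
$${\bf E}\,\Big|\frac{r_\cO(L)}{{\bf E}\,r_\cO}-1\Big|\ll d^\eps R^{-\delta},$$
whereas the classes with $r_\cO(L)>0$ have total weight at most $R$.
\item With $\fe=\disc\Lambda+\disc M$ one has
$${\bf E}\,\Big|\frac{r^*(L,M)}{r^*(\gen(\Lambda),M)}-1\Big|
\ll(N\fe)^Cd^\eps\Big(\frac d{\mu(M)^{n-m-1}}\Big)^\delta .$$
\end{enumerate}
\end{corollary}
\begin{proof}
By the Hasse--Minkowski theorem the local representations come from a primitive
representation by some lattice in the genus. For a given $\cO$ we may replace
$\Lambda$ by another lattice in its genus and assume that $\cO$ contains the
inclusion $M=\Lambda\cap W\to\Lambda$. Take $\fq=\fo$ and $\tau=1$. The piece of
$X_0$ belonging to $L$ has $\nu_0$-measure $1/(w_0|O(L)|)$. Counting the orbits
of $O(L)$ on the representations shows that it has $\nu_W$-measure
$r_\cO(L)/(w_W|O(L)|)$. In particular ${\bf E}\,r_\cO=\rho_1(W)$, and likewise
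for the sublattices. Every function on the classes with values $\pm1$ is a
$1$-function. Thus (\ref{sharp}) gives the estimate in (1). The converse is
Markov's inequality for the $r_{\cO|M'}$. In the same way (\ref{minimum}) gives
(2) for each $r_\cO$, and we sum over the genera $\cO$.
\end{proof}

For a single class we recover, for fixed $F$, the asymptotic formula of
\cite{elmw}, and with it the theorem of \cite{sp} without its auxiliary place.
As in \cite{sp}, a representation $\varphi$ of $M$ by $\Lambda$ has
imprimitivity bounded by $c\in\fo\setminus\{0\}$ if
$c(\Lambda\cap F\varphi(M))\subseteq\varphi(M)$, and similarly for the
completions.

\begin{corollary}\label{every}
For $M$ as in Corollary \ref{classes} one has
$$r^*(\Lambda,M)=r^*(\gen(\Lambda),M)\big(1+O(d^C\mu(M)^{-\delta})\big).$$
A lattice $M$ of rank at most $n-3$ with $\mu(M)\ge C\,N(c)^2d^C$ which is
represented by $\Lambda$ locally everywhere with imprimitivity bounded by $c$ has
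a global representation of this kind.
\end{corollary}
\begin{proof}
Each class has weight $\gg d^{-C}$, and $N\fe\le d$. So the formula follows from
Corollary \ref{classes}. In the second assertion the inverse images of the
completions of $\Lambda$ define a lattice $M'$ with $cM'\subseteq M\subseteq M'$
which is primitively represented locally everywhere. It satisfies
$\mu(M')\ge\mu(M)/N(c)^2$, and we apply the formula to $M'$.
\end{proof}

{\it Remark.}
\begin{enumerate}
\item The exponent $n-m-1$ in Corollary \ref{classes} cannot be increased. Let
$F=\Q$ and $\Lambda=\langle1,\dots,1,d\rangle$ with $d$ an odd prime, and let
$M=\langle t_1,\dots,t_m\rangle$ with distinct primes $t_i\equiv1\bmod8$ in
$[t,2t]$ different from $d$. Then $M$ is represented locally everywhere, and all
its representations are primitive. By the proof of Lemma \ref{siegel} they form
$O(1)$ genera. So the classes representing $M$ have total weight
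$\ll(dt)^\eps(t^{n-m-1}/d)^{m/2}$.
\item In the optimal range exceptional classes do occur. For $d\equiv1\bmod8$
the form $x_1^2+x_2^2+x_3^2+dx_4^2$ misses all $t<d$ with $t\equiv7\bmod8$. By
Corollary \ref{classes} almost all classes in its genus represent such a $t$ if
it is prime to $d$ and larger than $d^{1/2+\eps}$. We do not determine the best
exponent of $d$ in Corollary \ref{every}.
\item The first part of Corollary \ref{classes} has the same shape as the
threshold for the appearance of a fixed graph in a random graph \cite{bollobas},
which is governed by the subgraph with the smallest expected number of copies.
\item The results of \cite{elmw} apply to general semisimple groups and are
polynomially uniform in the discriminant of $F$; we make no such claim. Our
argument uses that a neighbour is determined by data modulo $\fp$. It also uses
$n-m\ge3$ throughout and gives nothing in codimension two, for which see
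\cite{kwy}.
\end{enumerate}

We finish with the consequence for a fixed form over $\Z$, stated in terms of
matrices. Let $S$ and $T$ be positive definite integral symmetric matrices of
sizes $n$ and $m$. Let $\Omega_q$ be the set of solutions of
${}^t\!XSX\equiv T\bmod q$ which have rank $m$ modulo each prime dividing $q$,
and let $\Omega_\infty=\{Y\in M_{nm}(\R)\mid{}^tYSY=1_m\}$. We give $\Omega_q$
the uniform and $\Omega_\infty$ the invariant probability measure, and use the
operator norm for maps from Euclidean $m$-space to $(\R^n,S)$.

\begin{theorem}\label{matrix}
Fix $S$, $m\le n-3$ and $\eps>0$. Then there is $\eta>0$ with the following
property. Let $q$ be a positive integer prime to $2\det S$, let $0<\tau\le1$, and
let $T$ satisfy:
\begin{enumerate}
\item For every prime $p$ the equation ${}^t\!XSX=T$ has a solution over $\Z_p$
of rank $m$ modulo $p$.
\item $\min\{{}^t{\bf y}T{\bf y}\mid{\bf 0}\ne{\bf y}\in\Z^m\}
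\ge(q/\tau)^{\frac{2n-m-1}{n-m-1}+\eps}$.
\end{enumerate}
Then for all $(X',Y)\in\Omega_q\times\Omega_\infty$ outside a set of measure
$O_{S,\eps}((q/\tau)^{-\eta})$ there is $X\in M_{nm}(\Z)$ with
$${}^t\!XSX=T,\qquad X\equiv X'\bmod q,\qquad\|XT^{-1/2}-Y\|\le\tau .$$
\end{theorem}
\begin{proof}
Let $L$ and $M$ be lattices with Gram matrices $S$ and $T$, and choose
$\Lambda\in\gen(L)$ with $M=\Lambda\cap W$. Take $\fq=q\Z$, and let
$f=\min(1,\dist(\cdot,\text{image of }X_W)/\tau)$. Then $\nu_W(f)=0$, so
(\ref{minimum}) gives $\nu_0(f)\ll(q/\tau)^{-\eta}$.

The points $x=gU$ with $L_x=L$ form one orbit of the compact group
$\prod_pO(L_p)\times O_V(\R)$, whose image in $X_0$ has measure $\gg_S1$. Such a
point determines a pair $(X',Y)$: the matrix $X'$ describes
$g:M/qM\to L/qL$, and $YT^{1/2}$ describes the restriction of $g_\infty$ to
$W\otimes\R$. By Hensel's lemma and Witt's theorem the group acts transitively
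on $\Omega_q\times\Omega_\infty$, so the pair is uniformly distributed. If
$f(x)<1$, there are $\gamma\in O_V(\Q)$ and $y\in\cL_W$ with
$\dist(\gamma y,x)\le\tau$. The matrix $X$ of $\gamma:M\to L$ then has the
required properties.
\end{proof}

The exponent in Theorem \ref{matrix} is best possible. Suppose that $\det T$ is
comparable to the $m$-th power of the minimum. By Siegel's formula there are
$\ll_S(\det T)^{(n-m-1)/2+\eps}$ primitive integral solutions, and each of them
serves a set of pairs of measure $\ll q^\eps(q/\tau)^{-m(2n-m-1)/2}$.

\end{document}
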